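\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\Hk}{\mathcal H^{k}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Rem}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\err}{\mathrm{err}_j}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{The Brezis--Merle theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study classical solutions of $-\Delta u=e^u$ in dimension $N\ge3$, assuming only a bound on the mass $\int e^u$. Although this bound is supercritical, we show that small mass on one ball implies a pointwise estimate. We then prove the Brezis--Merle trichotomy. Along a subsequence, solutions of bounded mass either converge with no concentration of mass, or tend to $-\infty$, or concentrate on an $(N-2)$-rectifiable set with density at least $4\pi$. No energy bound, stability, symmetry, or boundary condition is imposed. The planar quantization in multiples of $8\pi$ fails for every $N\ge3$. As applications, Keller--Segel steady states of small mass are constant in every smooth bounded domain, and the large-diffusion rigidity conjectured by Calanchi, Ciraolo, and Messina in the plane holds in all dimensions.
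\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Problem and main results}

Let $\Om\subset\R^N$ be a connected open set, and consider classical solutions of
\begin{equation*}
 -\Delta u=e^u\qquad\text{in }\Om. \tag{$L$}\label{eq:L}
\end{equation*}
This equation describes steady thermal ignition, isothermal self-gravitating gases, and chemotactic aggregates. In the last two models the prescribed quantity is the mass $\int e^u$.

For $N=2$, Brezis and Merle \cite{BM} proved that the mass alone governs compactness. Small mass gives an interior upper bound. A sequence of bounded mass has a subsequence which is locally bounded, or tends to $-\infty$, or concentrates at finitely many points, each carrying mass at least $4\pi$.

For $N\ge3$ the scale-invariant Lebesgue norm of $e^u$ is that of $L^{N/2}$. The potential of an $L^1$ function need not be exponentially integrable, so the planar argument fails at its first step. The monotonicity formula does not repair it directly, because it involves the Dirichlet integral, which the mass does not bound.

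We ask whether small mass nevertheless prevents concentration, and what can happen when the mass is merely bounded. The first two theorems answer these questions. Throughout the paper,
\[
 N\ge3,\qquad k=N-2,
\]
and $\Hk$ is the $k$-dimensional Hausdorff measure.

\begin{theorem}\label{thm:small}
There exist $\eta_0,C>0$, depending only on $N$, such that every solution of \eqref{eq:L} in $B_r$ with $\int_{B_r}e^u\le\eta_0r^k$ satisfies
\[
 \sup_{B_{r/2}}e^u\le Cr^{-N}\int_{B_r}e^u .
\]
\end{theorem}

\begin{theorem}\label{thm:BM}
Let $u_j$ be solutions of \eqref{eq:L} with $\sup_j\int_\Om e^{u_j}<\infty$. Along a subsequence, exactly one of the following holds.
\begin{enumerate}
\item The functions $u_j$ converge weakly in $H^1_{\mathrm{loc}}(\Om)$ to a weak solution $u$, and $e^{u_j}\to e^u$ in $L^1_{\mathrm{loc}}(\Om)$. The convergence is smooth outside a relatively closed $\Hk$-null set.
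\item $u_j\to-\infty$ locally uniformly in $\Om$.
\item $e^{u_j}\rightharpoonup\sigma_\infty$ as measures, the set $\Sigma=\spt\sigma_\infty$ is countably $\Hk$-rectifiable with $0<\Hk(\Sigma)<\infty$, and $u_j\to-\infty$ locally uniformly in $\Om\setminus\Sigma$. Moreover,
\[
 \sigma_\infty\ge4\pi\,\Hk\llcorner\Sigma .
\]
\end{enumerate}
\end{theorem}

For $k=0$ this is the statement of Brezis and Merle, since an $\mathcal H^0$-null set is empty. For $N\ge3$ the exceptional set in the first alternative can be nonempty: smooth radial solutions converge to $\log(2k/|x|^2)$.

In the plane, Li and Shafrir \cite{LS} showed that the concentrated masses are multiples of $8\pi$. This part of the theory does not extend.

\begin{theorem}\label{thm:nonquant}
There exists $\theta_0<8\pi$ with the following property. For every $\theta\in(\theta_0,8\pi)$ and every $k$-plane $P$, there are solutions $u_j$ of \eqref{eq:L} in $\R^N$ with $e^{u_j}\rightharpoonup\theta\,\Hk\llcorner P$.
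\end{theorem}

The proof of Theorem~\ref{thm:small} also applies at a Neumann boundary. Let $M$ be a smooth compact connected Riemannian $N$-manifold, with or without boundary, for example the closure of a smooth bounded domain. Write $\ave{\cdot}$ for the mean over $M$.

\begin{theorem}\label{thm:unique}
For every $b_0\ge0$ there exists $m_*=m_*(M,b_0)>0$ such that, for $0\le b\le b_0$ and $0<m<m_*$, the only classical solution of
\begin{equation}\label{eq:KS}
 -\Delta w+bw=m\left(\frac{e^w}{\int_Me^w}-\frac1{|M|}\right),
 \qquad\partial_\nu w=0,\qquad\ave w=0
\end{equation}
is $w=0$.
\end{theorem}

The case $b=0$ is the mean field equation, and the case $b>0$ describes the steady states of the Keller--Segel system with cell mass $m$.

\begin{corollary}\label{cor:CCM}
Let $\alpha>1$. If $\eps$ is sufficiently large, depending on $\alpha$ and $M$, then every classical Neumann solution of $-\eps\Delta u=e^u-1-\alpha u$ on $M$ is constant.
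\end{corollary}

\subsection{Relation to previous work}

Corollary~\ref{cor:CCM} concerns the steady equation in the work of Seo \cite{SeoP} on a planar heat equation with exponential source and large diffusion. There, concentration is the only obstacle to homogenization, and it is measured by comparing the height of a profile with the logarithm of its width. The Moser--Trudinger inequality gives the energy needed to reach a given height. Jensen's inequality and a localized version of Kaplan's argument \cite{Kaplan} show which heights cannot be sustained. Once concentration is excluded, oscillations contract. We use elliptic counterparts of these last two steps in Lemma~\ref{lem:kaplan}, in Section~\ref{ssec:unique}, and in Proposition~\ref{prop:empty}. The main new difficulty is that no $H^1$ bound is available.

In higher dimensions, Wang \cite{Wang} obtained regularity under a small-mass condition for \emph{stable} solutions of \eqref{eq:L}. Da Lio \cite{DaLio} proved partial regularity for stationary $H^1$ solutions in dimension three, and Da Lio and Hyder \cite{DH} studied sequences of such solutions. These works treat weak solutions, while ours are classical. On the other hand, the earlier estimates known to us require stability or depend on the Dirichlet integral, which diverges in the third alternative of Theorem~\ref{thm:BM}. Concentration in codimension two was constructed for the Keller--Segel problem in symmetric domains by Agudelo and Pistoia \cite{AP}. To our knowledge, neither Theorem~\ref{thm:small} nor Theorem~\ref{thm:BM} was known for any $N\ge3$.

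Two-dimensional uniqueness results for small mass are due to Struwe and Tarantello \cite{ST} and to Senba and Suzuki \cite{SS}. The planar case of Corollary~\ref{cor:CCM} was conjectured in \cite{CCM} and proved in \cite{SeoE}.

Several tools come from geometric analysis. Our test functions are sums of potentials of the radial vector fields behind monotonicity formulas such as Pacard's \cite{Pacard}. The maximum principle for the set where the energy diverges is modeled on White's treatment of area blow-up \cite{White}, and its use for rectifiability is related to the work of Santilli \cite{Santilli}. The selection of a good slice follows Lin \cite{Lin} and uses Allard's constancy argument \cite{Allard}. The bifurcation in Theorem~\ref{thm:nonquant} is of the kind introduced by Dancer \cite{Dancer}.

\subsection{Strategy of the proof and organization of the paper}

\emph{Small mass.} Write $u=v-H$, where $v$ is the potential of $e^u$. Most of the energy of $v$ lies in balls on which the scale-invariant mass reaches a level $\lambda$. We build a test function adapted to these balls. In the Pohozaev identity it produces a gain and an error of the same order. When $K$ dyadic levels are used together, the gains add up but the errors do not. A positivity property of the stress of a Newtonian potential lets us localize without knowing the energy on a larger ball.

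\emph{Trichotomy.} The same positivity gives a maximum principle for the set where the energy diverges, and hence its rectifiability. If the density there were below $4\pi$, some normal two-plane would carry too little mass to build up the required height. Density at least $4\pi$, in turn, is incompatible with a finite limit, by Jensen's inequality.

\emph{Failure of quantization.} Periodic solutions bifurcate from the cylinder over a planar bubble, and their oscillation lowers the mass per unit length.

Section~\ref{sec:prelim} contains the basic estimates. Section~\ref{sec:small} proves Theorems~\ref{thm:small} and~\ref{thm:unique}. Sections~\ref{sec:geometry} and~\ref{sec:density} prove Theorem~\ref{thm:BM}, and Section~\ref{sec:nonquant} proves Theorem~\ref{thm:nonquant}. Section~\ref{sec:conclusion} lists some remaining questions.

\section{Analytical framework}\label{sec:prelim}

We identify nonnegative functions with measures. In this section and in Sections~\ref{ssec:test}--\ref{ssec:decay}, the constants $c,C>0$ depend only on $N$.

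\subsection{Potentials and local pairs}

Let $a$ be a symmetric matrix field on $\R^N$ with $\frac12I\le a\le2I$ and Lipschitz constant at most $1$. Variable coefficients are needed only for Theorem~\ref{thm:unique}. Let $G$ be the Green function of $-\dv(a\nabla)$ on $\R^N$, let $\Gamma_x$ be the fundamental solution for the constant matrix $a(x)$, and let $\Gamma$ be that of $-\Delta$. For $x,z\in B_4$,
\begin{equation}\label{eq:green}
\begin{gathered}
 c|z-x|^{-k}\le G(z,x)\le C|z-x|^{-k},\\
 |\nabla_zG(z,x)-\nabla\Gamma_x(z-x)|\le C|z-x|^{-k-1/2}.
\end{gathered}
\end{equation}
The first line holds on all of $\R^N$ by \cite{LSW}. For the second, take a cutoff $\chi$ equal to $1$ on $B_5$. The operator maps $G(\cdot,x)-\chi\Gamma_x(\cdot-x)$ to a compactly supported function of size $O(|z-x|^{-k-1})$. This difference is therefore $O(|z-x|^{1/2-k})$ in $B_5$, and the interior gradient estimate applies.

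A \emph{pair} $(\sigma,H)$ consists of a bounded function $\sigma\ge0$ vanishing outside $B_4$ and a function $H\in C^1(\overline B_3)$ such that
\[
 \sigma=e^{v-H}\quad\text{in }B_3,\qquad\text{where } v=\int G(\cdot,y)\sigma(y)\,dy .
\]
We associate with it the quantities
\begin{gather*}
 m=\int\sigma,\qquad L=1+\sup_{B_3}(|H|+|\nabla H|),\qquad J(x,\rho)=\rho^{-k}\sigma(B(x,\rho)),\\
 \Rem=m^2+\int_{B_2}\int|x-y|^{1/2-k}\,d\sigma(y)\,d\sigma(x).
\end{gather*}
The pair is \emph{cold} if $H\ge1$ and $|\nabla H|\le H$ in $B_3$. In that case $H\ge cL$ in $B_3$.

If $s\le1$ and $\sigma=e^{v-H}$ holds on $B(x_0,4s)$, the \emph{zoom} at $x_0$ with factor $s$ is the pair
\begin{equation}\label{eq:zoom}
\begin{aligned}
 \sigma'(y)&=s^2\sigma(x_0+sy)\one_{B_4}(y),\\
 H'(y)&=H(x_0+sy)+2\log\frac1s-v^{\mathrm{far}}(x_0+sy),
\end{aligned}
\end{equation}
with coefficients $a(x_0+sy)$. Here $v^{\mathrm{far}}$ is the potential of the mass outside $B(x_0,4s)$. Its $C^1$ norm on $B(x_0,3s)$ is at most $C(s)m$.

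\subsection{Height and concentration scale}

\begin{lemma}\label{lem:kaplan}
Every pair satisfies $J(x,\rho)\le C(L+\log(1/\rho))$ for $x\in B_2$ and $\rho\le1$. Consequently,
\begin{equation}\label{eq:R}
 \Rem\le Cm\,(s^{1/4}L+ms^{-k})\qquad(0<s\le1).
\end{equation}
\end{lemma}

\begin{proof}
Write $J=J(x,\rho)$. By \eqref{eq:green}, $v\ge cJ$ on $B(x,\rho)$. Integrating $\sigma=e^{v-H}$ over this ball gives $J\ge c\rho^2e^{cJ-L}$, which implies the first assertion. The inner integral in $\Rem$ equals $(k-\frac12)\int_0^\infty\rho^{1/2}J\,d\rho/\rho$. Use the first assertion for $\rho\le s$, and $J\le m\rho^{-k}$ for $\rho>s$.
\end{proof}

\subsection{Positivity of the stress}

For a symmetric matrix $B$, set
\[
 \Q(B)=(a\nabla v\cdot\nabla v)\tr(aB)-2\,Ba\nabla v\cdot a\nabla v .
\]
The expression $\Q(Y\otimes Y)$ has no pointwise sign. Because $\sigma\ge0$, however, its integral is nonnegative up to a lower-order term.

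\begin{lemma}\label{lem:stress}
Let $\zeta\ge0$ be supported in $\overline B_{3/2}$, let $Y$ be a vector field, and suppose that both have $C^{1/2}(B_2)$ norm at most $A$. Then
\begin{gather}
 c\int\zeta v\sigma-C_A\Rem\le\int\zeta|\nabla v|^2\le C\int\zeta v\sigma+C_A\Rem,\label{eq:energy}\\
 \int\zeta\,\Q(Y\otimes Y)\ge-C_A\Rem.\label{eq:positive}
\end{gather}
Moreover, for every open set $Z$,
\begin{equation}\label{eq:outside}
 \int_{Z^c}\zeta|\nabla v|^2\le C\int\zeta(x)\int_{\dist(x,Z^c)}^\infty J(x,\rho)\,\frac{d\rho}\rho\,d\sigma(x)+C_A\Rem .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf M$ be a $C^{1/2}$ matrix field supported in $\overline B_{3/2}$. Then $\int\mathsf M\nabla v\cdot\nabla v=\iint K\,d\sigma\,d\sigma$, where
\[
 K(x,y)=\int\mathsf M(z)\nabla_zG(z,x)\cdot\nabla_zG(z,y)\,dz .
\]
For $x\notin B_2$ this kernel is bounded and $\mathsf M(x)=0$. For $x\in B_2$ we freeze $\mathsf M$ and $a$ at $x$. By \eqref{eq:green} and the formula
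\[
 \int_{\R^N}|z-x|^{-k-1/2}|z-y|^{-k-1}\,dz=C|x-y|^{1/2-k},
\]
the kernel differs by at most $C\|\mathsf M\|_{C^{1/2}}|x-y|^{1/2-k}$ from
\[
 K_0(x,y)=\int_{\R^N}\mathsf M(x)\nabla\Gamma_x(z-x)\cdot\nabla\Gamma_x(z-y)\,dz .
\]
Hence replacing $K$ by $K_0$ costs at most $C\|\mathsf M\|_{C^{1/2}}\Rem$.

To compute $K_0$, a linear change of variables lets us assume $a(x)=I$. Fourier inversion of $\xi_i\xi_l/|\xi|^4$ gives, with $e=(x-y)/|x-y|$,
\[
 \int\partial_i\Gamma(z-x)\,\partial_l\Gamma(z-y)\,dz=\tfrac12\Gamma(x-y)(\delta_{il}-k\,e_ie_l).
\]
For $\mathsf M=\zeta a$ we obtain $K_0=\zeta(x)\Gamma(x-y)$, which proves \eqref{eq:energy}. For the matrix of the form $\zeta\Q(Y\otimes Y)$ we obtain
\[
 K_0=k\,\zeta(x)\Gamma(x-y)\,(Y(x)\cdot e)^2\ge0,
\]
which proves \eqref{eq:positive}.

For \eqref{eq:outside}, use $|\nabla_zG(z,x)|\le C|z-x|^{-k-1}$ and $\zeta(z)\le\zeta(x)+A|z-x|^{1/2}$. With $d=\dist(x,Z^c)$,
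\[
 \int_{|z-x|\ge d}|z-x|^{-k-1}|z-y|^{-k-1}\,dz\le C\max\{|x-y|,d\}^{-k}.
\]
The integral of the right-hand side against $d\sigma(y)$ is $C\int_d^\infty J\,d\rho/\rho$.
\end{proof}

\subsection{A localized Pohozaev inequality}

Let $X$ be Lipschitz and compactly supported in $B_3$. Multiply $-\dv(a\nabla v)=\sigma$ by $X\cdot\nabla v$ and use $\sigma\nabla v=\nabla\sigma+\sigma\nabla H$. Summing over repeated indices, we find
\begin{multline}\label{eq:poho}
 \int\bigl[(a\nabla v\cdot\nabla v)\dv X-2(a\nabla v)_i\,\partial_iX_l\,\partial_lv\bigr]\\
 =2\int\sigma(\dv X-X\cdot\nabla H)-\int(X\cdot\nabla a)\nabla v\cdot\nabla v .
\end{multline}

\begin{lemma}\label{lem:poho}
Let $\phi\in C^\infty(\overline B_2)$ satisfy $\phi\le0$ outside $B_{3/2}$ and $\|\phi\|_{C^{1,1/2}}\le A$. Put $\zeta=\phi_+^2$. Then
\[
 \int\zeta\,\Q(D^2\phi)\le C\int\zeta\sigma|D^2\phi|
 +C\int\zeta|\nabla\phi|\bigl(|\nabla a||\nabla v|^2+L\sigma\bigr)+C_A(m+\Rem).
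\]
\end{lemma}

\begin{proof}
Take $X=\zeta a\nabla\phi$ in \eqref{eq:poho}. On the left, the derivative of $\zeta$ contributes $2\int\phi_+\Q(\nabla\phi\otimes\nabla\phi)$, which is at least $-C_A\Rem$ by \eqref{eq:positive}. On the right it contributes at most $C_Am$. The other terms are estimated directly.
\end{proof}

The energy on the right carries the same weight as the energy on the left. This is what makes a local estimate possible.

\section{Small mass and uniqueness}\label{sec:small}

\subsection{Test functions adapted to the mass}\label{ssec:test}

\begin{lemma}\label{lem:test}
Let $(\sigma,H)$ be a pair, let $m\le\lambda\le1$, and put $\tau=(m/\lambda)^{1/k}$. There exist an open set $Z$ and a smooth function $\psi$ such that, in $B_2$,
\begin{gather}
 \|\psi\|_{C^{1,1/2}}\le C\tau^{1/2},\qquad
 \Q(D^2\psi)\ge(c\one_Z-C\tau^{1/2})|\nabla v|^2,\label{eq:test1}\\
 |D^2\psi(x)|\le C\int_0^\infty\frac{J(x,\rho)}\lambda\,\one_{\{J(x,\rho)\le2^k\lambda\}}\,\frac{d\rho}\rho,\label{eq:test2}\\
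 J(x,\rho)\le2^k\lambda\qquad\text{whenever }\rho\ge\dist(x,Z^c).\label{eq:test3}
\end{gather}
\end{lemma}

\begin{proof}
For $x\in B_2$, let $r(x)$ be the largest $\rho$ with $J(x,\rho)\ge\lambda$, and let $r(x)=0$ if there is none. Then $r(x)\le\tau$. Since $\sigma$ is bounded, the positive values of $r$ are bounded away from zero. Vitali's lemma gives finitely many disjoint balls $B(x_i,r_i)$, with $r_i=r(x_i)$, such that the balls $B(x_i,5r_i)$ cover $\{r>0\}$. They satisfy $J(x_i,r_i)=\lambda$ and $J(x_i,\rho)\le\lambda$ for $\rho\ge r_i$.

Set $Z=\bigcup_iB(x_i,10r_i)$. If $r(x)=0$, then \eqref{eq:test3} is immediate. Otherwise $x\in B(x_i,5r_i)$ for some $i$, so $\rho\ge5r_i$ and $B(x,\rho)\subset B(x_i,2\rho)$. This proves \eqref{eq:test3}.

Define
\[
 d_i(x)^2=a(x_i)^{-1}(x-x_i)\cdot(x-x_i)+r_i^2,\qquad
 \psi_i=\int_1^{d_i}s^{1-k}\,ds,\qquad\psi=\sum_ir_i^k\psi_i .
\]
Let $n(x,\rho)$ be the sum of $r_i^k$ over all $i$ with $d_i(x)\le\rho$. For each such $i$,
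\[
 B(x_i,r_i)\subset B(x,3\rho)\subset B(x_i,5\rho).
\]
Disjointness therefore gives
\begin{equation}\label{eq:count}
 \rho^{-k}n(x,\rho)\le3^k\,\frac{J(x,3\rho)}\lambda\,\one_{\{J(x,3\rho)\le2^k\lambda\}} .
\end{equation}
Since $|D^2\psi|\le C\sum r_i^kd_i^{-k}=Ck\int_0^\infty\rho^{-k}n\,d\rho/\rho$, this proves \eqref{eq:test2}.

By \eqref{eq:count} we also have $n\le C\min\{\rho,\tau\}^k$, and hence
\begin{equation}\label{eq:sum}
 \sum_ir_i^kd_i(x)^{1/2-k}\le C\tau^{1/2}.
\end{equation}
On $B_2$ we have $|\psi_i|+|\nabla\psi_i|\le Cd_i^{1/2-k}$ and
\[
 |\nabla\psi_i(x)-\nabla\psi_i(y)|\le C|x-y|^{1/2}\bigl(d_i(x)^{1/2-k}+d_i(y)^{1/2-k}\bigr).
\]
This gives the first part of \eqref{eq:test1}.

If $a=I$ and $x_i=0$, a direct computation gives
\[
 \Q(D^2\psi_i)=k\,d_i^{-k-2}\bigl(r_i^2|\nabla v|^2+2(x\cdot\nabla v)^2\bigr).
\]
A constant matrix reduces to this case by a linear change of variables. Replacing $a(x_i)$ by $a(x)$ in $\Q$ costs at most $Cd_i^{1-k}|\nabla v|^2$. Multiplying by $r_i^k$, summing, and using \eqref{eq:sum}, we obtain the second part of \eqref{eq:test1}.
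\end{proof}

\subsection{Decay of the mass}\label{ssec:decay}

For a cold pair, write $h=\inf_{B_3}H$.

\begin{proposition}\label{prop:decay}
Let $\eta>0$. If a cold pair has $m$ sufficiently small and $h$ sufficiently large, depending on $\eta$ and $N$, then
\[
 \sigma(B_1)\le\eta m+Ce^{-h/2}.
\]
\end{proposition}

\begin{proof}
Fix a large integer $K$. For $K<n\le2K$, let $\psi^{(n)}$ and $Z_n$ be given by Lemma~\ref{lem:test} with $\lambda=2^{-n}$. If $m$ is small in terms of $K$, the quantities $C\tau^{1/2}$ in \eqref{eq:test1} have sum at most $1/8$. Set
\[
 \phi=2-|x|^2+\sum_n\psi^{(n)},\qquad\zeta=\phi_+^2,\qquad W=\int\zeta v\sigma .
\]
Then $\phi\ge\frac12$ in $B_1$, and Lemmas~\ref{lem:stress} and~\ref{lem:poho} apply with $A=C$. None of the constants below depends on $K$.

We first count the active scales. Let
\[
 \mathcal N_\lambda(x)=\int_0^\infty\min\{1,J(x,\rho)/\lambda\}\,\frac{d\rho}\rho .
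\]
The range $e^{-v(x)}\le\rho\le1$ contributes at most $v(x)$, and the range $\rho\ge1$ at most $Cm/\lambda$. If $\rho<e^{-v(x)}$, then $\sigma(x)\le1/\rho$, while $\int J(x,\rho)\,dx=C\rho^2m$. By Fubini's theorem,
\begin{equation}\label{eq:scales}
 \int\zeta\,\mathcal N_\lambda\,d\sigma\le W+Cm/\lambda .
\end{equation}

By \eqref{eq:outside}, \eqref{eq:test3}, and \eqref{eq:scales},
\[
 \int_{Z_n^c}\zeta|\nabla v|^2\le C2^{-n}W+C(m+\Rem).
\]
Together with \eqref{eq:energy} and \eqref{eq:test1}, summation over $n$ yields
\begin{equation}\label{eq:gain}
 \int\zeta\,\Q(D^2\phi)\ge(cK-C)W-CK(m+\Rem).
\end{equation}

In contrast, the integrands in \eqref{eq:test2} form a geometric series:
\[
 \sum_{K<n\le2K}2^nJ\,\one_{\{2^nJ\le2^k\}}\le C\min\{1,4^KJ\}.
\]
Hence $|D^2\phi|\le C(1+\mathcal N_{4^{-K}})$. Lemma~\ref{lem:poho}, \eqref{eq:energy}, and \eqref{eq:scales} give
\begin{equation}\label{eq:loss}
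 \int\zeta\,\Q(D^2\phi)\le C(W+Lm+4^Km+\Rem).
\end{equation}

Taking $s=m^{1/k}$ in \eqref{eq:R} gives $\Rem\le Cm(1+m^{1/(4k)}L)$. So, for large $K$, then small $m$ and large $h$, the inequalities \eqref{eq:gain} and \eqref{eq:loss} imply $W\le CLm/K$. On $B_1\cap\{v\ge H/2\}$ we have $\zeta v\ge cL$, so this set has mass at most $Cm/K$. On the rest of $B_1$ we have $\sigma\le e^{-h/2}$. It remains to choose $K\ge C/\eta$.
\end{proof}

\begin{proposition}\label{prop:bounded}
If a cold pair has $m$ sufficiently small and $h$ sufficiently large, depending only on $N$, then $v\le1$ in $B_{1/2}$.
\end{proposition}

\begin{proof}
Zoom at $x\in B_{1/2}$ with factor $1/8$. By \eqref{eq:zoom}, for small $m$ the new pair is cold and $h'\ge h+2$. Proposition~\ref{prop:decay} with $\eta=8^{-k}/4$ gives $m'\le m/4+Ce^{-h/2}$. Thus $q=m+Ae^{-h/2}$ satisfies $q'\le q/2$ for a suitable $A=A(N)$. If $q$ is small, the step can be repeated indefinitely at the same center. Hence $J(x,\rho)\le Cq\rho^{1/3}$ for $\rho\le1$, and
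\[
 v(x)\le C\int_0^\infty J(x,\rho)\,\frac{d\rho}\rho\le Cq .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By scaling, let $r=1$. Put $m=\int_{B_1}e^u$, $v=\Gamma*(e^u\one_{B_1})$, and $H=v-u$. The function $H$ is harmonic and $-H\le u$. The mean value property and Jensen's inequality give $e^{-H}\le Cm$ in $B_{3/4}$. For small $m$, the function $H$ is therefore positive there, and $|\nabla H|\le CH$ in $B_{5/8}$.

Zoom at $x\in B_{1/2}$ with a small factor $s=s(N)$. If $m$ is small enough, the resulting pair satisfies the hypotheses of Proposition~\ref{prop:bounded}. Hence $v(x)\le1+Cm$, and $e^{u(x)}\le Ce^{-H(x)}\le Cm$.
\end{proof}

\subsection{Contraction of oscillations}\label{ssec:unique}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Consider solutions of \eqref{eq:KS} with $m\to0$. Constants may now depend on $M$ and $b_0$. Write $\sigma=me^w/\int e^w=e^{w-\ell}$. By Jensen's inequality, $\ell\ge\log(|M|/m)\to\infty$.

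The Neumann Green function of $-\Delta+b$ on mean-zero functions is bounded below, uniformly in $b$. Hence $w\ge-Cm$ and $\|w\|_1\le Cm$. Since $w\le\ell+\log_+\sigma$, we also have $\|w\|_{4N}\le C\ell$. Interpolation gives $\|w\|_{2N}=o(\ell)$.

Near a boundary point, take Fermi coordinates and replace the normal coordinate by $\int_0^{x_N}\sqrt{\det g}\,dx_N$. The volume density becomes $1$, and $g^{iN}=0$ on the boundary for $i<N$. After even reflection, $w$ satisfies
\[
 -\dv(a\nabla w)=\sigma-\ave\sigma-bw
\]
with Lipschitz coefficients. Interior points have similar charts. After fixed linear changes and dilations, each chart contains $B_5$, and $a$ extends to $\R^N$ with the bounds of Section~\ref{sec:prelim}. The right-hand side is multiplied by a fixed constant, which changes $\ell$ by $O(1)$. Finitely many of the balls $B_{1/2}$ cover $M$.

In such a chart, let $v$ be the potential of the rescaled density restricted to $B_4$. Interior estimates give
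\[
 \|v-w\|_{C^1(B_3)}\le C(m+\|w\|_{2N})=o(\ell).
\]
So $H=\ell+v-w$ defines a cold pair with $h\ge\ell/2$. Proposition~\ref{prop:bounded} shows that $\sup_M\sigma\to0$.

Finally, test \eqref{eq:KS} with $w$. Since $|\sigma(x)-\sigma(y)|\le(\sup\sigma)|w(x)-w(y)|$,
\[
 \int|\nabla w|^2\le\frac1{2|M|}\iint(\sigma(x)-\sigma(y))(w(x)-w(y))\le(\sup\sigma)\int w^2 .
\]
For small $m$, the Poincar\'e inequality forces $w=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CCM}]
Integration and Jensen's inequality give $e^{\ave u}\le\ave{e^u}=1+\alpha\ave u$. Hence $\ave{e^u}\le C(\alpha)$. The function $u-\ave u$ solves \eqref{eq:KS} with $b=\alpha/\eps$ and $m=|M|\ave{e^u}/\eps$, so Theorem~\ref{thm:unique} applies.
\end{proof}

\section{Geometry of the concentration set}\label{sec:geometry}

From now on $a=I$. Unnamed constants may depend on the sequence under consideration, but not on $j$, and we pass to subsequences freely.

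\subsection{Mass concentration and energy divergence}

Let $u_j$ be as in Theorem~\ref{thm:BM}, with $\sigma_j=e^{u_j}\rightharpoonup\sigma_\infty$. Put $v_j=\Gamma*(\sigma_j\one_\Om)$ and $H_j=v_j-u_j$. The potentials $v_j$ converge in $L^1_{\mathrm{loc}}$. As in the proof of Theorem~\ref{thm:small}, the harmonic functions $H_j$ are locally bounded below. Harnack's inequality leaves two cases.
\begin{itemize}
\item In the \emph{bounded case}, $H_j$ converges locally smoothly.
\item In the \emph{divergent case}, $H_j\to\infty$ and $|\nabla H_j|\le CH_j$ on compact sets.
\end{itemize}

Define
\[
 \Sigma=\{x\in\Om:\ \sigma_\infty(\overline B(x,r))\ge\eta_0r^k\text{ whenever }\overline B(x,r)\subset\Om\}.
\]
By Theorem~\ref{thm:small}, the functions $\sigma_j$, and hence $v_j$ and $\nabla v_j$, are uniformly bounded near each point outside $\Sigma$. In particular $\Sigma$ is relatively closed. The density theorem \cite[Theorem~2.56]{AFP} gives
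\begin{equation}\label{eq:size}
 \Hk(\Sigma)\le C\sigma_\infty(\Sigma)<\infty .
\end{equation}

We may assume that $\int_B|\nabla v_j|^2$ has a limit in $[0,\infty]$ for every rational ball $B\Subset\Om$. Let $S$ be the set of points near which this limit is always infinite. Then $S$ is a relatively closed subset of $\Sigma$, and the energy is bounded on compact subsets of $\Om\setminus S$.

Zoom the whole sequence at a point with a fixed small factor. We obtain pairs of bounded mass, for which either $L_j$ is bounded, or the pairs are cold and $L_j\to\infty$. We call such a sequence \emph{normalized} and keep the same notation for it. Apart from the dilation, zooming changes $\nabla v_j$ by bounded functions, so it respects $S$.

Write $\err$ for any quantity of size $O(1)+o(L_j)$. By \eqref{eq:R}, $\Rem_j=\err$. For a cold pair, separating the sets $\{v\ge H/2\}$ and $\{v<H/2\}$ gives $L\sigma\le C(N)(v\sigma+1)$ in $B_3$. Hence, for fixed $\zeta$ as in Lemma~\ref{lem:stress},
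\begin{equation}\label{eq:E1}
 L_j\int\zeta\sigma_j\le C(N)\int\zeta|\nabla v_j|^2+\err .
\end{equation}
This is trivially true in the bounded case as well. It shows that $S=\Sigma$ in the divergent case. It also shows that, in both cases,
\begin{equation}\label{eq:E2}
 \err=o\Bigl(\int_B|\nabla v_j|^2\Bigr)\qquad\text{for every ball }B\subset B_{3/2}\text{ meeting }S .
\end{equation}
Finally, Lemma~\ref{lem:poho} and \eqref{eq:E1} give a constant $C_1=C_1(N)$ such that, for fixed $\phi$ as in that lemma,
\begin{equation}\label{eq:E3}
 \int\phi_+^2\bigl(\Q(D^2\phi)-C_1|\nabla\phi||\nabla v_j|^2\bigr)\le\err .
\end{equation}

\subsection{A maximum principle}

Let $\tr_kB$ denote the sum of the $k$ smallest eigenvalues of $B$.

\begin{lemma}\label{lem:max}
Consider a normalized sequence. If $\phi$ is smooth and $\phi|_S$ has a local maximum at $x_0\in S\cap B_1$, then
\[
 \tr_kD^2\phi(x_0)\le C_1|\nabla\phi(x_0)| .
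\]
\end{lemma}

\begin{proof}
Suppose not. Write $D^2\phi(x_0)=B+Y\otimes Y$, where $B$ is obtained by lowering the largest eigenvalue to the second largest. Then $\Q(B)\ge\tr_kD^2\phi(x_0)\,|\nabla v_j|^2$. Replace $\phi$ by $\phi-\phi(x_0)-|x-x_0|^4+\delta$. On a small ball $B(x_0,r)$,
\[
 \Q(D^2\phi)-C_1|\nabla\phi||\nabla v_j|^2\ge c|\nabla v_j|^2+\Q(Y\otimes Y).
\]
For small $\delta>0$ we have $\phi<0$ on $S\cap\{r\le|x-x_0|\le2r\}$. Decrease $\phi$ outside $B(x_0,r)$ so that it is negative outside $B(x_0,2r)$. The compact set $\{\phi\ge0\}\setminus B(x_0,r)$ does not meet $S$, so it carries bounded energy. Now \eqref{eq:E3} and \eqref{eq:positive} give $\int\phi_+^2|\nabla v_j|^2\le\err$. Since $\phi(x_0)>0$, this contradicts \eqref{eq:E2}.
\end{proof}

A similar barrier compares the energies on concentric balls where $S$ is flat. Write $x=(x',z)\in\R^2\times\R^k$.

\begin{lemma}\label{lem:flat}
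There exists $\delta_0=\delta_0(N)>0$ with the following property. Consider a normalized sequence with $0\in S$ and $S\cap\overline B_{3/2}\subset\{|x'|\le\delta_0\}$. Put $E_j=\int_{B_{1/2}}|\nabla v_j|^2$, and assume $\sup_{B_3}|\nabla H_j|=o(E_j)$. Then, along a subsequence,
\[
 E_j^{-1}\nabla v_j\otimes\nabla v_j\rightharpoonup\mathsf P\qquad\text{as measures in }B_{5/4}.
\]
The measure $\mu=\tr\mathsf P$ is finite and supported on $S$, and
\begin{equation}\label{eq:stationary}
 \mu(\overline B_{1/2})\ge1,\qquad\dv(\mu I-2\mathsf P)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi(z)=e^{-A|z|^2}-e^{-2A}$, with $A$ so large that $\Delta\psi>C_1|\nabla\psi|$ for $\frac14\le|z|\le2$. Put $\phi=\psi(z)+K|x'|^2$, with $K$ large in terms of $\psi$. Then
\[
 \Q(D^2\phi)=\Delta\psi\,|\nabla v_j|^2-2D^2\psi\,\nabla_zv_j\cdot\nabla_zv_j+4K|\nabla_zv_j|^2
 \ge\Delta\psi\,|\nabla v_j|^2 .
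\]
For small $\delta_0$, the following hold in $\overline B_2\cap\{|x'|\le2\delta_0\}$: $\phi\ge c$ for $|z|\le5/4$, $\phi<0$ for $|z|\ge1.45$, and $\Delta\psi\ge C_1|\nabla\phi|+c$ for $|z|\ge1/4$. Decrease $\phi$ in $\{|x'|>2\delta_0\}$ so that it is negative for $|x'|\ge3\delta_0$. The energy is bounded where $\phi_+$ has been changed. Hence \eqref{eq:E3} and \eqref{eq:E2} give
\[
 \int_{B_{5/4}}|\nabla v_j|^2\le CE_j+\err\le CE_j .
\]
The weak limit therefore exists, and it is supported on $S$ because $E_j\to\infty$. Dividing \eqref{eq:poho} by $E_j$ gives the equation in \eqref{eq:stationary}.
\end{proof}

\subsection{Rectifiability}

\begin{proposition}\label{prop:rect}
The set $S$ is countably $\Hk$-rectifiable. If it is nonempty, then $\Hk(S)>0$.
\end{proposition}

\begin{proof}
We work with a normalized sequence near a point of $S$. Let $S_u\subset S$ be any Borel set which meets every $k$-dimensional $C^1$ manifold in an $\Hk$-null set. We claim that
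\begin{equation}\label{eq:pieces}
 \sigma_\infty\bigl((S\setminus S_u)\cap B(x_0,2r)\bigr)\ge cr^k\qquad(x_0\in S\cap B_{1/4},\ r<\tfrac14).
\end{equation}

Consider the convex function $f(y)=\max\{x\cdot y-|x|^2/2:\ x\in S\cap\overline B_1\}$. By Alexandrov's theorem it is twice differentiable at almost every $y\in B(x_0,r)$. At such a point, $\xi=\nabla f(y)$ is the point of $S$ nearest to $y$, so $|\xi-y|<r$. Let $B=D^2f(y)+\delta I$ with $\delta>0$. For $x\in S$ near $\xi$, evaluate the second-order expansion of $f$ at $y+B^{-1}(x-\xi)$. This gives
\[
 x\cdot y-\tfrac12|x|^2+\tfrac12B^{-1}(x-\xi)\cdot(x-\xi)\le f(y),
\]
with equality at $x=\xi$. By Lemma~\ref{lem:max}, $\tr_kB^{-1}\le k+C_1$. Letting $\delta\to0$, we see that $D^2f(y)$ has at least $k$ eigenvalues not smaller than $(k+C_1)^{-1}$.

By the Lusin--Whitney theorem, there is a compact set $Y\subset B(x_0,r)$, of more than half its measure, on which $\xi$ agrees with a $C^1$ map whose derivative is $D^2f$. Near each point of $Y$, this map embeds all $k$-planes of a suitable direction. By Fubini's theorem, $Y\cap\xi^{-1}(S_u)$ is a null set. Shrinking $Y$ slightly, we may assume $\xi(Y)\subset S\setminus S_u$.

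For $0<t<1/2$, the map $y\mapsto(1-t)\xi(y)+ty$ is injective on $Y$, since $\xi$ is monotone. Its Jacobian is at least $ct^2$, and its image lies in the $tr$-neighborhood $U_t$ of $\xi(Y)$. Take a maximal family of disjoint balls of radius $tr$ centered on $\xi(Y)\subset\Sigma$. Each has $\sigma_\infty$-measure at least $\eta_0(tr)^k$, so
\[
 ct^2r^N\le|U_t|\le C(tr)^2\sigma_\infty(U_t).
\]
Letting $t\to0$ proves \eqref{eq:pieces}.

Now let $S_u$ be the purely unrectifiable part of $S$. By \eqref{eq:pieces} and the density theorem, $\Hk(S_u\cap B_{1/4})$ is at most a constant times the measure of $S_u$ under $\sigma_\infty\llcorner(S\setminus S_u)$, which is zero. Finally, if $\Hk(S)=0$, then $S_u=S$ is an admissible choice, and \eqref{eq:pieces} shows that $S$ is empty.
\end{proof}

Let $\theta$ be the Radon--Nikodym density of $\sigma_\infty$ with respect to $\Hk\llcorner S$. By rectifiability and differentiation of measures, $\Hk$-almost every $x_0\in S$ has a $k$-plane $P$ such that
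\begin{equation}\label{eq:tangent}
 s^{-k}\sigma_\infty(x_0+s\,\cdot)\rightharpoonup\theta(x_0)\,\Hk\llcorner P\qquad(s\to0).
\end{equation}
The lower bound defining $\Sigma$ shows that $\theta(x_0)>0$. It also shows that $s^{-1}(S-x_0)\cap\overline B_{3/2}$ lies in any given neighborhood of $P$ when $s$ is small.

\section{The density threshold and the trichotomy}\label{sec:density}

\subsection{Logarithmic growth on slices}

In the plane, mass less than $4\pi$ cannot raise a potential to height $2\log(1/\rho)$ at scale $\rho$. We show that the same holds on many two-dimensional slices. Let $D_r$ be the ball of radius $r$ in $\R^k$.

\begin{lemma}\label{lem:slice}
Let $0<\beta<\beta'$ and $0<r<1$, and let $\sigma\ge0$ be bounded and supported in $\overline B_4$. There is a set $F\subset\R^k$ with
\[
 |F|\le\frac{\sigma(\R^2\times D_1)}{4\pi\beta}
\]
such that, for $x\in\R^2\times(D_r\setminus F)$ and $0<\rho\le1$,
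\begin{equation}\label{eq:slice}
 \int_{|y-x|>\rho}\Gamma(x-y)\,d\sigma(y)\le2\beta'\log\frac1\rho+C .
\end{equation}
Here $C$ depends only on $N,\beta,\beta',r$, and an upper bound for $\int\sigma$.
\end{lemma}

\begin{proof}
The mass outside $\R^2\times D_1$ contributes a bounded amount, so we discard it. Set
\[
 n(z)=\frac1{4\pi}\int\sigma(x',z)\,dx',\qquad g_t=e^{t\Delta_z}n,\qquad\bar g_t=\frac1t\int_0^tg_s\,ds .
\]
Hopf's maximal ergodic inequality for positive $L^1$--$L^\infty$ contractions \cite{Krengel} states that $F=\{\sup_t\bar g_t>\beta\}$ has measure at most $\|n\|_1/\beta$. Since $g_t=\bar g_t+t\partial_t\bar g_t$, outside $F$ we have
\[
 \int_t^1g_s\,\frac{ds}s\le\beta\Bigl(1+\log\frac1t\Bigr).
\]

Let $p_s$ be the heat kernel of $\R^N$, so that $\Gamma=\int_0^\infty p_s\,ds$. Bounding its two-dimensional factor by $(4\pi s)^{-1}$ gives $(p_s*\sigma)(x',z)\le g_s(z)/s$. By scaling, there is $\delta\in(0,1)$ such that
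\[
 \Gamma(x)\le\frac{\beta'}\beta\int_{\delta\rho^2}^\infty p_s(x)\,ds\qquad(|x|\ge\rho).
\]
The times $s\ge1$ contribute a bounded amount, and \eqref{eq:slice} follows.
\end{proof}

\subsection{The lower bound for the density}

\begin{proposition}\label{prop:4pi}
We have $\sigma_\infty\ge4\pi\,\Hk\llcorner S$.
\end{proposition}

\begin{proof}
Suppose that \eqref{eq:tangent} holds with $0<\theta<4\pi$ and $P=\{x'=0\}$. A diagonal argument gives solutions in $B_5$ with $\sigma_j\rightharpoonup\theta\,\Hk\llcorner P$. They belong to the divergent case, since otherwise $\sigma_j\ge e^{-H_j}$ would be locally bounded away from zero. Zoom again at the origin, with factors tending to zero sufficiently slowly. We obtain a cold normalized sequence with the same limit and with $\sup_{B_3}|\nabla H_j|=o(L_j)$. For this sequence $S=\Sigma\subset P$, and \eqref{eq:E1} gives $S=P$ in $B_{3/2}$ and $E_j\ge cL_j$. Thus Lemma~\ref{lem:flat} applies.

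\emph{Step 1: most slices carry energy of order $E_j$.} Test \eqref{eq:stationary} with a cutoff multiple of the field $(x',0)$. Since $\mu$ is supported on $P$, this gives
\begin{equation}\label{eq:tilt}
 \int_{B_{6/5}}|\nabla_zv_j|^2=o(E_j).
\end{equation}
Let $\chi(x')$ be a cutoff equal to $1$ for $|x'|\le1/4$ and to $0$ for $|x'|\ge1/2$. For $z\in D_1$, put
\[
 e_j(z)=E_j^{-1}\int\chi|\nabla v_j|^2\,dx',\qquad t_j(z)=E_j^{-1}\int\chi|\nabla_zv_j|^2\,dx' .
\]
Use \eqref{eq:poho} with fields $\chi(x')(0,Y(z))$. By \eqref{eq:tilt}, we obtain
\[
 \nabla e_j=\dv T_j+f_j,\qquad T_j,f_j\to0\ \text{ in }L^1(D_1).
\]
So $e_j$ converges in distributions to a constant $e_*$, and $e_*>0$ by \eqref{eq:stationary}.

The convergence also holds in measure. Indeed, for $\varphi\in C_c^\infty(D_1)$,
\[
 \varphi e_j=\Delta^{-1}\dv\dv(\varphi T_j)+\Delta^{-1}\dv\tilde f_j,
\]
where $\tilde f_j$ is supported in $D_1$ and bounded in $L^1$. The first term tends to zero in distributions, and in measure by the weak $(1,1)$ estimate for singular integrals. The second term is precompact in $L^1_{\mathrm{loc}}$, so it converges there to $\varphi e_*$.

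\emph{Step 2: choice of a slice.} Choose $\theta/(4\pi)<\beta<\beta'<1$, and then $r<1$ with $|D_r|>\theta|D_1|/(4\pi\beta)$. By Lemma~\ref{lem:slice}, estimate \eqref{eq:slice} holds for $z$ in a subset of $D_r$ whose measure is bounded below. By Step~1 and the Hardy--Littlewood inequality, we can choose $z_j$ in this subset such that $e_j(z_j)\ge e_*/2$ and, uniformly in $\rho>0$,
\begin{equation}\label{eq:maximal}
\begin{gathered}
 \sigma_j(\{|z-z_j|<\rho\})\le C\rho^k,\\
 \int_{|z-z_j|<\rho}e_j\le C\rho^k,\qquad
 \int_{|z-z_j|<\rho}t_j\le o(1)\rho^k .
\end{gathered}
\end{equation}
Here $e_j$ and $t_j$ are extended by zero.

Define
\[
 J_j^*(\rho)=\max_{|x'|\le1/2}J((x',z_j),\rho),
\]
and let $\rho_j>0$ be the smallest radius with $J_j^*(\rho_j)=\eta_0/2$. It exists and tends to zero, because the points $(0,z_j)$ accumulate on $\Sigma$. Let $x_j=(x_j',z_j)$ attain the maximum. Then $x_j'\to0$, since $\sigma_j$ is locally bounded off $P$.

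\emph{Step 3: the energy is at most logarithmic.} By \eqref{eq:maximal},
\[
 J_j^*\le C,\qquad\int_{\R^2}J((x',z_j),\rho)\,dx'\le C\rho^2 .
\]
Theorem~\ref{thm:small} gives $J_j^*(\rho)\le C(\rho/\rho_j)^2$ for $\rho\le\rho_j$, and the mass bound gives $J_j^*(\rho)\le C\rho^{-k}$. Since $|\nabla v_j(x)|\le C\int_0^\infty J(x,\rho)\rho^{-2}\,d\rho$,
\begin{equation}\label{eq:log}
\begin{aligned}
 \tfrac12e_*E_j
 &\le C\iint_{\rho<s}\Bigl(\int J((x',z_j),\rho)\,dx'\Bigr)J_j^*(s)\,\frac{d\rho\,ds}{\rho^2s^2}\\
 &\le C\int_0^\infty J_j^*(s)\,\frac{ds}s\le C\log\frac1{\rho_j}.
\end{aligned}
\end{equation}

\emph{Step 4: the contradiction.} Let $(\sigma_j',H_j')$ be the zoom at $x_j$ with factor $\rho_j$, and let $v_j'$ be its potential. By \eqref{eq:maximal}, its mass is bounded and $\rho_j|\nabla v_j^{\mathrm{far}}|\le C$ on $B(x_j,3\rho_j)$. Hence \eqref{eq:zoom}, \eqref{eq:slice}, and \eqref{eq:log} give, in $B_3$,
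\[
 H_j'\ge2(1-\beta')\log\frac1{\rho_j}-C\ge cE_j,\qquad|\nabla H_j'|=o(E_j).
\]
These pairs are cold, and $\sigma_j'(B_1)=\eta_0/2$. By \eqref{eq:E1},
\begin{equation}\label{eq:lower}
 \int_{B_{3/2}}|\nabla v_j'|^2\ge cE_j .
\end{equation}

On the other hand, \eqref{eq:maximal} shows that $E_j^{-1}|\nabla v_j'|^2$ converges to a finite measure $\mu'$ in $B_2$, and that $\int_{B_2}|\nabla_zv_j'|^2=o(E_j)$. Using \eqref{eq:poho} with fields parallel to $P$, we find $\nabla_z\mu'=0$ in $B_2$. By the choice of $\rho_j$, every $y\in B_2\cap\{z=0\}$ satisfies $\sigma_j'(B(y,1))\le\eta_0/2$. Theorem~\ref{thm:small} then shows that $\mu'$ vanishes near $\{z=0\}$. Invariance in $z$ gives $\mu'=0$ in $B_2$, contradicting \eqref{eq:lower}.
\end{proof}

\subsection{The trichotomy}

\begin{proposition}\label{prop:empty}
In the bounded case, $S$ is empty.
\end{proposition}

\begin{proof}
Suppose not. By Proposition~\ref{prop:rect}, some point of $S$ satisfies \eqref{eq:tangent}. After a rotation and a fixed zoom at this point, Lemma~\ref{lem:flat} applies, since $\nabla H_j$ is bounded.

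Test \eqref{eq:stationary} with $g(|x-y|)(x-y)$, where $g$ is a nonincreasing cutoff. Since $\mathsf P\ge0$, we obtain $\int(kg+|x-y|g')\,d\mu\le0$. Thus $r^{-k}\mu(B(y,r))$ is nondecreasing in $r$. Let $\omega_k$ be the volume of the unit ball in $\R^k$. The density
\[
 \Theta(y)=\lim_{r\to0}\frac{\mu(B(y,r))}{\omega_kr^k}
\]
is locally bounded and upper semicontinuous, and $\mu=\Theta\,\Hk\llcorner S$ by rectifiability. The function $(1-|y|)\Theta(y)$ attains a positive maximum over $\overline B_1$ at some $x_1\in B_1$. For small $r$,
\[
 \Theta(x_1)\,\omega_kr^k\le\mu(B(x_1,r))\le(1+Cr)\,\Theta(x_1)\,\Hk(S\cap B(x_1,r)).
\]
Hence $\Hk(S\cap B(x_1,r))\ge(1-Cr)\omega_kr^k$.

Let $u$ be the $L^1_{\mathrm{loc}}$ limit of $u_j$. Since $S$ is Lebesgue null, Fatou's lemma and Proposition~\ref{prop:4pi} give
\[
 -\Delta u=\sigma_\infty\ge e^u+4\pi\,\Hk\llcorner S .
\]
The mean $\bar u(r)$ of $u$ over $\partial B(x_1,r)$ is finite and nonincreasing. Using $N\omega_N=2\pi\omega_k$ and Jensen's inequality, we find
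\[
 -r\bar u'(r)=\frac{\sigma_\infty(B(x_1,r))}{N\omega_Nr^k}\ge2-Cr+\frac1Nr^2e^{\bar u(r)} .
\]
So $y(t)=\bar u(e^{-t})-2t$ satisfies $y'\ge e^y/N-Ce^{-t}$ for almost all large $t$. Then $y-Ce^{-t}$ is a supersolution of $y'=e^y/N$, and it becomes infinite at a finite value of $t$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BM}]
In the bounded case, Proposition~\ref{prop:empty} shows that $u_j$ is bounded in $H^1_{\mathrm{loc}}$. By \eqref{eq:energy}, $e^{u_j}$ is locally bounded in $L\log L$, so it converges to $e^u$ in $L^1_{\mathrm{loc}}$. Hence $\sigma_\infty(\Sigma)=0$, and \eqref{eq:size} gives $\Hk(\Sigma)=0$. Elliptic estimates give smooth convergence off $\Sigma$. This is the first alternative.

In the divergent case, $u_j=v_j-H_j\to-\infty$ locally uniformly off $\Sigma$, so $\spt\sigma_\infty=\Sigma=S$. If this set is empty, the second alternative holds. Otherwise the third follows from \eqref{eq:size} and Propositions~\ref{prop:rect} and~\ref{prop:4pi}.
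\end{proof}

\section{Failure of quantization}\label{sec:nonquant}

For $y\in\R^2$, let $\ell=\log(1+|y|^2)$ and $V=8e^{-2\ell}$. Then $\Delta\ell=V/2$, $\int V=8\pi$, and $\log V$ is the planar bubble. Stereographic projection relates $-\Delta-V$ to $-\Delta_{S^2}-2$. Hence $-\Delta-V$ has exactly one negative eigenvalue $-\kappa^2$, with a radial eigenfunction $\psi$. Its bounded radial kernel is spanned by $Z_0=(1-|y|^2)/(1+|y|^2)$.

\begin{proof}[Proof of Theorem~\ref{thm:nonquant}]
Let $\mathcal X$ be the space of bounded continuous functions on $\R^2\times\R$ which are radial in $y$, and even and $2\pi/\kappa$-periodic in $z$. We seek solutions $U=\log8-\gamma\ell+w$ with $w\in\mathcal X$ and $\gamma$ near $2$. The equation becomes
\begin{equation}\label{eq:bif}
 w=(-\Delta+V)^{-1}\Bigl[V\bigl(w+e^{w+(2-\gamma)\ell}-\gamma/2\bigr)\Bigr].
\end{equation}
A radial barrier shows that $(-\Delta+V)^{-1}$ maps functions of size $O(e^{-3\ell/2})$ boundedly into $L^\infty$. So the right-hand side is smooth in $(w,\gamma)$ for $|\gamma-2|<1/4$.

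The operator $w\mapsto(-\Delta+V)^{-1}(Vw)$ is compact on $\mathcal X$. To see this, approximate the multiplier $V$ by compactly supported ones, and use interior estimates and the exterior maximum principle. The linearization of \eqref{eq:bif} at $(0,2)$ is therefore Fredholm of index zero. It is symmetric for the weight $V$. By Fourier expansion in $z$, its kernel is spanned by $Z_0$ and $Z_1=\psi(y)\cos\kappa z$.

Write $w=s_0Z_0+sZ_1+w^\perp$ and solve for $w^\perp$ by Lyapunov--Schmidt reduction. There remain two smooth equations $F_0=F_1=0$ in $(s_0,s,\gamma)$, obtained by projecting on $Z_0$ and $Z_1$. Translation by half a period shows that $F_1$ is odd in $s$. At $(0,0,2)$ we have $\partial_{s_0}F_0=\partial_sF_1=0$ and, up to nonzero factors,
\[
 \partial_\gamma F_0=\int_{\R^2}V(\ell+\tfrac12)Z_0,\qquad
 \partial_{s_0}\partial_sF_1=\int_{\R^2}VZ_0\psi^2 .
\]
The first integral is negative, because $\int VZ_0=0$, $Z_0$ decreases in $|y|$, and $\ell$ increases. The second equals $\kappa^2\int\psi^2$. This follows by differentiating the eigenvalue $-\lambda^2\kappa^2$ of $-\Delta-\lambda^2V(\lambda\,\cdot)$ at $\lambda=1$. The implicit function theorem, applied to $(F_0,F_1/s)$, gives a curve of solutions $U_s$ with $\gamma(0)=2$. For $s\ne0$ they are not constant in $z$.

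Since $w$ is bounded and $\Delta w$ is integrable over a period, $\nabla w$ is square integrable over a period and $\int\Delta w=0$. The mass per unit length is thus $4\pi\gamma$. Apply the Pohozaev identity over one period with the field $\chi(y/R)(y,0)$, where $\chi$ is a radial cutoff, and let $R\to\infty$. As $\nabla U+\gamma\nabla\ell\in L^2$, we obtain, per unit length,
\[
 2\int|\partial_zU_s|^2+8\pi\gamma^2=4\int e^{U_s}=16\pi\gamma .
\]
Hence $\gamma(s)<2$ for $s\neq0$. By continuity, $4\pi\gamma(s)$ takes every value $\theta$ in some interval $(\theta_0,8\pi)$. The functions
\[
 u_j(x)=U_s(jx_1,jx_2,jx_3)+2\log j
\]
solve \eqref{eq:L} in $\R^N$, and $e^{u_j}\rightharpoonup\theta\,\Hk\llcorner\{x_1=x_2=0\}$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:conclusion}

The planar theory survives in higher dimensions because the Pohozaev identity forces concentrated mass to spread along a set of codimension two. In the two normal directions the mass is scale invariant, and the planar competition between height and width takes over.

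The optimal density in Theorem~\ref{thm:BM} remains undetermined. Our results place it in $[4\pi,8\pi)$. Following the periodic branch of Section~\ref{sec:nonquant} globally may help to locate it.

Two structural questions also remain. In the first alternative, the cylinders over the singular solution in $\R^3$ suggest that the exceptional set has dimension at most $N-3$. In the third, we have not shown that $\sigma_\infty$ is absolutely continuous with respect to $\Hk\llcorner\Sigma$. A local energy bound of order $L_j$ would be a natural first step toward this.

\end{document}
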